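\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\HS}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\lieu}{\mathfrak{u}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title[Ideal triangles in higher rank]{Ideal triangles in higher rank and a thin subgroup of $SL_3(\mathbb{Z})$ that is not relatively Anosov}
\author{Claude}
\date{Autonomous unpublished manuscript}

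\begin{document}

\begin{abstract}
Let $G$ be a simple Lie group with a $\Theta$-positive structure, for instance $PSL_n(\RR)$. To each positive triple of flags we attach an ideal triangle in the symmetric space of $G$. Its sides are the hypersurfaces from which two opposite diamonds are seen with the same visual measure. For $SL_3(\RR)$ we recover the parallel domains of Lejtreger and Lema. Every maximal geodesic lamination cuts the locally symmetric space of every Hitchin, maximal or $\Theta$-positive representation into such triangles. The Fock--Goncharov coordinates are the parameters for gluing them, and we determine exactly which gluings are complete.

We also answer two questions about $SL_3$. The critical exponent of the ideal triangle reflection group is strictly decreasing in the triple ratio on $[1,\infty)$. Finally, we exhibit a finitely generated thin subgroup of $SL_3(\ZZ)$ that is not relatively Anosov, which answers a question of Kapovich.
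\end{abstract}

\maketitle

\section*{Introduction}

A maximal geodesic lamination cuts a hyperbolic surface into ideal triangles. Conversely, ideal triangles can be glued with shears, and the result is complete precisely when the shears around each puncture add up to zero \cite{Th}.

The coordinates of Fock--Goncharov \cite{FG} and Bonahon--Dreyer \cite{BD} extend the algebra of this picture to Hitchin representations. They are defined from configurations of flags, and one would like to know which pieces of the symmetric space they describe. Lejtreger and Lema \cite{LL} recently found such a piece for $SL_3(\RR)$, the \emph{parallel domain} of a positive triple. They proved that it is a fundamental domain for a one-parameter family of representations of the ideal triangle reflection group $W_3$. Their walls are swept out by totally geodesic submanifolds of codimension two, which most symmetric spaces do not have.

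In this paper we construct ideal triangles for all groups with a positive structure, and we prove the decomposition theorem and the completeness criterion for all positive representations.

\subsection*{The setup}

Let $G$ be a simple Lie group with a $\Theta$-positive structure in the sense of Guichard and Wienhard \cite{GW}. This covers the split groups, the Hermitian groups of tube type, the groups $SO(p,q)$ and an exceptional family. Write $\XX$ for the symmetric space and $\FF=G/P_\Theta$ for the flag manifold.

In $\FF$, the role of arcs of the circle is played by open sets called \emph{diamonds}. A diamond $D$ has two extremities and an opposite diamond $D^\vee$, which corresponds to the complementary arc. A geodesic of $\HH^2$ is the set of points from which two complementary arcs are seen under the same angle. This is the description that we generalize. Each $q\in\XX$ has a visual probability measure $\nu_q$ on $\FF$, and we define the \emph{wall} of $D$ as
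$$\WW(D)=\{q\in\XX:\nu_q(D)=\nu_q(D^\vee)\}.$$
A wall is the zero set of a bounded harmonic function. We will obtain its regularity from the maximum principle, and the disjointness of walls from the nesting of diamonds.

\subsection*{Main results}

A positive triple of flags determines a diamond for each of its three pairs, and hence three walls.

\begin{thmintro}[Propositions \ref{prop:wall}, \ref{prop:triangle} and \ref{prop:sl3}]
\label{intro:triangle}
Walls are contractible real analytic hypersurfaces. The three walls of a positive triple $(F_1,F_2,F_3)$ are pairwise disjoint and bound an open cell $\TT(F_1,F_2,F_3)$. For $G=SL_3(\RR)$, this cell is the parallel domain of the triple.
\end{thmintro}

We call $\TT(F_1,F_2,F_3)$ an \emph{ideal triangle}. Through the boundary map of a positive representation, each geodesic of $\HH^2$ gives a wall and each ideal triangle of $\HH^2$ gives an ideal triangle of $\XX$.

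\begin{thmintro}[Theorem \ref{thm:closed}]
\label{intro:closed}
Let $\Sigma$ be a closed oriented hyperbolic surface of genus $g$, let $\rho:\pi_1(\Sigma)\to G$ be $\Theta$-positive, and let $\lambda$ be any maximal geodesic lamination of $\Sigma$. Then $\XX$ is the disjoint union of the walls and ideal triangles given by the lift of $\lambda$. In particular, the walls cut $\rho(\pi_1(\Sigma))\backslash\XX$ into $4g-4$ ideal triangles.
\end{thmintro}

For a punctured surface, a positive representation comes with a \emph{framing}, which is a flag fixed by the holonomy of each puncture. We call a puncture a \emph{funnel} if this flag is an attracting or a repelling fixed point.

\begin{thmintro}[Theorem \ref{thm:punctured}]
\label{intro:punctured}
Consider a positive framed representation of a punctured surface, and an ideal triangulation. The corresponding ideal triangles tile an open subset of $\XX$. Its complement is a disjoint union of closed half-spaces, one for each lift of a funnel. In particular, the triangles tile $\XX$ if and only if there are no funnels.
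\end{thmintro}

For $PSL_n(\RR)$, the Fock--Goncharov coordinates describe the shapes of the triangles and the shears between them. The theorem says that the glued manifold is incomplete exactly when, at some puncture, the moduli of the eigenvalues are strictly monotone in the order given by the framing. For $n=2$ this is Thurston's criterion. For $n\geq3$ the complete gluings have non-empty interior, in contrast with rank one. The fundamental domain theorem of \cite{LL} is a special case, and it holds for every $G$ (Corollary \ref{coro:W3}).

Our last two results concern questions raised in \cite{LL}, and their proofs do not use walls. Let $\rho_\tau:W_3\to SL_3(\RR)$ be the representation with triple ratio $\tau>0$. Lejtreger and Lema ask whether its critical exponent $h_\XX(\rho_\tau)$ is strictly decreasing for large $\tau$. This holds on the largest possible interval, and also for the Hilbert critical exponent $h_H$.

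\begin{thmintro}[Theorem \ref{thm:monotone}]
\label{intro:monotone}
We have $h_\XX(\rho_\tau)=h_H(\rho_\tau)$, and this function of $\tau$ is strictly decreasing on $[1,\infty)$.
\end{thmintro}

A subgroup of $SL_3(\ZZ)$ is \emph{thin} if it is Zariski dense and has infinite index. As recalled in \cite[Appendix A]{LL}, Kapovich asked whether all thin subgroups of $SL_3(\ZZ)$ are relatively Anosov \cite[Problem 3.16]{KDK}. The answer is negative, even for undistorted groups with two generators and no unipotents.

\begin{thmintro}[Theorem \ref{thm:thin}]
\label{intro:thin}
Let
$$a=\begin{pmatrix}1&1&0\\1&2&0\\0&0&1\end{pmatrix},\qquad
b=\begin{pmatrix}4&0&1\\-3&0&-1\\-3&1&0\end{pmatrix}.$$
For every $k\geq5$, the group $\langle a^k,b^k\rangle<SL_3(\ZZ)$ is free, thin and quasi-isometrically embedded, and each of its non-trivial elements has three eigenvalues of distinct moduli. It is not relatively Anosov, for any choice of peripheral subgroups.
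\end{thmintro}

The candidate proposed in \cite{LL} was an integral representation of $W_3$ with negative triple ratio. We do not decide whether that representation is faithful. Nor do we settle the related question of Dey and Hurtado \cite{DH}, whether a finitely generated discrete subgroup of $SL_3(\RR)$ acting minimally on flags must be a lattice.

\subsection*{Related work}

The idea of an ideal triangle in $\XX$ bounded by three walls is due to \cite{LL}, where an extension to closed surfaces for $SL_3(\RR)$ is announced. We take the theory of diamonds from \cite{GW,GLW}. Positive framed representations are parametrized in \cite{FG} for split groups and in \cite{GRW} in general.

Burelle and Treib \cite{BT} used nested intervals of flags to build fundamental domains for positive free groups in certain projective spaces and spheres. Davalo and Riestenberg \cite{DR} gave a criterion for Finsler Dirichlet domains of Anosov groups to be finite-sided, as well as examples where they are not. Our walls involve no basepoint, and depend only on a diamond.

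Theorem \ref{intro:monotone} relies on the positivity of matrix entries discovered in \cite{FG}; see \cite{Gu} for convexity and domination results for lengths in these coordinates.

Zariski dense undistorted free subgroups of $SL_3(\RR)$ that are not Anosov were constructed by Carvajales, Lessa and Potrie \cite{CLP}. Their basic example has an element of infinite order whose non-real eigenvalues have argument in $\pi\mathbb{Q}$, and $SL_3(\ZZ)$ has no such element. We use instead a tangency between two loxodromic elements, analogous to the heteroclinic connections of Avila, Bochi and Yoccoz \cite{ABY}. Divergent subgroups of $SL_3(\RR)$ are studied in \cite{DT}.

\subsection*{Organization of the paper}

Section \ref{sec:positivity} collects what we need about diamonds. Sections \ref{sec:walls} and \ref{sec:triangles} construct the walls and the ideal triangles. Theorems \ref{intro:closed} and \ref{intro:punctured} are proved in Section \ref{sec:reps}, and Theorem \ref{intro:monotone} in Section \ref{sec:exponents}. Appendix \ref{sec:thin} proves Theorem \ref{intro:thin} and can be read on its own.

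\section{Positivity and diamonds}
\label{sec:positivity}

This section fixes notation and states the results of \cite{GW,GLW} that we use. The reader may keep in mind $G=PSL_n(\RR)$. There $\FF$ is the space of full flags, and the semigroup $N$ below consists of the totally positive upper triangular unipotent matrices.

\subsection{The positive semigroup}

Let $G$ be a connected simple Lie group with trivial center and a $\Theta$-positive structure. Grade its Lie algebra as $\lieg=\bigoplus_k\lieg_k$, where the degree of a restricted root is the sum of its coefficients on $\Theta$. The unipotent radical $U$ of $P_\Theta$ has Lie algebra $\lieu=\bigoplus_{k>0}\lieg_k$, which is generated by $\lieg_1$. Write
$$\pi:U\to U/[U,U]=\lieg_1$$
for the projection.

Let $x_\infty,x_0\in\FF$ be the flags fixed by $P_\Theta$ and by its opposite. The map $u\mapsto ux_0$ identifies $U$ with the set of flags transverse to $x_\infty$, and we use this identification throughout.

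Let $\Gh\supset G$ be the group of automorphisms of $\lieg$ that act trivially on the restricted Dynkin diagram. It acts on $\FF$, and on $\XX$ by isometries. For $PSL_n(\RR)$ it is $PGL_n(\RR)$.

The positive structure consists of a closed acute convex cone $c_\alpha$ in each summand of $\lieg_1=\bigoplus_{\alpha\in\Theta}\lieu_\alpha$. Let $\overline N$ be the semigroup generated by the sets $\exp(c_\alpha)$, and let $N$ be its interior in $U$. By \cite[Theorems 1.3 and 1.4]{GW}:
\begin{itemize}
\item[(P1)] $N$ is a connected component of the set of flags transverse to $x_0$ and $x_\infty$. Its closure in $U$ is $\overline N$, and $N\overline N\cup\overline NN\subset N$.
\item[(P2)] Every element of $\overline N$ is a product of a bounded number of elements of the sets $\exp(c_\alpha)$.
\end{itemize}
The set $C=\pi(\overline N)=\bigoplus_\alpha c_\alpha$ is a closed acute convex cone. Write $u\leq v$ when $u^{-1}v\in\overline N$, and $u<v$ when $u^{-1}v\in N$.

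\begin{lemma}
\label{lem:order}
The relation $\leq$ is a closed partial order on $U$. Its intervals $\{w:u\leq w\leq v\}$ are compact, and monotone sequences contained in an interval converge. Moreover, $u<v$ if and only if $u\leq v$ and $u,v$ are transverse.
\end{lemma}

\begin{proof}
Some linear form is positive on $C\setminus\{0\}$. By (P2), the restriction of $\pi$ to $\overline N$ is therefore proper and vanishes only at the identity. This gives antisymmetry and the compactness of intervals. Two accumulation points of a monotone sequence are each below the other, so they agree. The last claim follows from (P1), since a connected component of a set is closed in that set.
\end{proof}

\subsection{Diamonds and reflections}

A \emph{diamond} is a set $D=gNx_0$ with $g\in\Gh$, considered together with its \emph{extremities} $gx_0$ and $gx_\infty$. Its \emph{opposite} is the diamond $D^\vee=gN^{-1}x_0$. The following facts are in \cite[Section 2]{GLW}.
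\begin{itemize}
\item[(D1)] These notions are symmetric in the two extremities, $D^\vee$ does not depend on $g$, and $D\cap D^\vee=\emptyset$. The diamonds with given extremities are finite in number and pairwise disjoint.
\item[(D2)] If $D$ has extremities $a,b$ and $c\in D$, exactly one diamond with extremities $c,b$ is contained in $D$.
\end{itemize}

Let $\eps\in\Gh$ be the involution acting by $(-1)^k$ on $\lieg_k$. It sends $c_\alpha$ to $-c_\alpha$, so it exchanges $N$ and $N^{-1}$. Note that $\lieg_1$ is the orthogonal in $\lieu$ of $[\lieu^-,\lieu^-]$ for the Killing form, where $\lieu^-=\bigoplus_{k<0}\lieg_k$. Hence an element of $\Gh$ preserving $\{x_0,x_\infty\}$ preserves or reverses the grading, and so commutes with $\eps$.

We can thus define the \emph{reflection} of a transverse pair by
$$\eps(gx_0,gx_\infty)=g\eps g^{-1}.$$
It depends continuously and equivariantly on the pair. It exchanges each diamond having these extremities with its opposite.

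\subsection{Positive maps}

Let $\Lambda\subset\partial\HH^2$ have at least three points. An \emph{arc} will be a closed arc $I\subset\partial\HH^2$ whose endpoints are distinct and belong to $\Lambda$. We write $I^c$ for the other arc with the same endpoints.

\begin{defi}
A map $\xi:\Lambda\to\FF$ is \emph{positive} if each arc $I$ can be given a diamond $D_I$ with extremities $\xi(\partial I)$, in such a way that
$$D_{I^c}=D_I^\vee,\qquad \xi(\Lambda\cap\operatorname{int}I)\subset D_I,\qquad D_J\subset D_I\ \text{ whenever } J\subset I.$$
\end{defi}

The diamonds $D_I$ are determined by $\xi$. The definition says that $\xi$ sends cyclically ordered tuples to positive tuples in the sense of \cite{GW,GLW}. Equivalently, each such tuple can be moved by $\Gh$ to the form $(u_1,\ldots,u_k,x_\infty)$ with $u_1<\dots<u_k$. We write $\eps_I$ for the reflection of the pair $\xi(\partial I)$.

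\begin{lemma}
\label{lem:chart}
Let $\xi$ be positive and $z\in\Lambda$. Order $\Lambda\setminus\{z\}$ using either orientation of the circle. After applying an element of $\Gh$, we have $\xi(z)=x_\infty$ and $D_{[x,z]}=\xi(x)N$ for all $x\neq z$. Consequently, for $x<y$,
$$\xi(x)<\xi(y)\qquad\text{and}\qquad D_{[x,y]}\subset\{u\in U:\xi(x)<u<\xi(y)\}.$$
\end{lemma}

\begin{proof}
Normalize so that $\xi(z)=x_\infty$, and so that $\xi(x)=1$ and $D_{[x,z]}=N$ for one point $x$. If $y>x$ then $\xi(y)\in N$, so $\xi(y)N\subset N$, and (D2) gives $D_{[y,z]}=\xi(y)N$. If $y<x$, apply the same argument to the opposite diamonds. The last inclusion holds because $D_{[x,y]}\subset D_{[x,z]}\cap D_{[y,z]}^\vee$.
\end{proof}

\begin{lemma}
\label{lem:notunipotent}
Suppose that $\Lambda$ is dense and that $J\subset\operatorname{int}I$. Then $\overline{D_J}\subset D_I$, and $\eps_J\eps_I$ is not a unipotent automorphism of $\lieg$.
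\end{lemma}

\begin{proof}
Use Lemma \ref{lem:chart} with $z\notin I$. Then $\overline{D_J}$ lies in the compact order interval between the extremities of $D_J$. By (P1), all its points are transverse to both extremities of $D_I$. Since $\overline{D_J}$ is connected and meets $D_I$, it is contained in $D_I$.

Put $g=\eps_J\eps_I$. Applying the first part to $I^c\subset\operatorname{int}J^c$, we get
$$g\overline{D_I}=\eps_J\overline{D_{I^c}}\subset\eps_JD_{J^c}=D_J\subset D_I.$$
Take $x\in\partial D_I$. For $n\geq1$, the flag $g^nx$ stays in the compact set $g\overline{D_I}\subset D_I$, while $g^{-n}x$ stays outside the open set $D_I$.

Now $\FF$ embeds equivariantly in the projective space of an exterior power of $\lieg$. If $g$ were unipotent, the homogeneous coordinates of $g^nx$ would be polynomial in $n$. The limits of $g^nx$ as $n\to+\infty$ and as $n\to-\infty$ would then agree, which is impossible.
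\end{proof}

\section{Walls in the symmetric space}
\label{sec:walls}

We now attach a half-space to each diamond. We then study how these half-spaces move along a positive map.

\subsection{Visual measures}

For $q\in\XX$, the stabilizer $K_q<G$ acts transitively on $\FF$. The \emph{visual measure} $\nu_q$ is the unique $K_q$-invariant probability measure on $\FF$. It has a positive smooth density which depends smoothly on $q$, and $g_*\nu_q=\nu_{gq}$ for $g\in\Gh$.

For a Borel set $A\subset\FF$, the function $q\mapsto\nu_q(A)$ is harmonic \cite{Fu}, and hence real analytic. Indeed, the average of $\nu_p$ over any $K_q$-orbit of points $p$ is $K_q$-invariant, so it equals $\nu_q$. This gives the mean value property on spheres.

\subsection{The walls}

\begin{defi}
For a diamond $D$, set
$$f_D(q)=\nu_q(D)-\nu_q(D^\vee).$$
The \emph{wall} and the \emph{half-space} of $D$ are $\WW(D)=\{f_D=0\}$ and $\HS(D)=\{f_D>0\}$.
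\end{defi}

The construction is $\Gh$-equivariant, and $\XX=\HS(D)\sqcup\WW(D)\sqcup\HS(D^\vee)$.

\begin{rmk}
\label{rmk:fixed}
An element of $\Gh$ that exchanges $D$ and $D^\vee$ changes the sign of $f_D$. Its fixed points in $\XX$ therefore lie on $\WW(D)$. For instance, $\eps$ fixes the standard flat pointwise, so a wall contains the flats joining the extremities of its diamond.
\end{rmk}

\begin{prop}
\label{prop:wall}
The wall $\WW(D)$ is a closed real analytic hypersurface. There is a diffeomorphism $\RR\times\WW(D)\to\XX$ which is the identity on $\{0\}\times\WW(D)$ and sends $(0,\infty)\times\WW(D)$ onto $\HS(D)$. In particular, $\WW(D)$ is contractible and $\overline{\HS(D)}=\{f_D\geq0\}$.
\end{prop}

\begin{proof}
We may assume that $D=N$. Fix a non-zero vector $E$ in one of the cones $c_\alpha$, and put $u_t=\exp(tE)$. Then
$$f_D(u_tq)=\nu_q(u_{-t}N)-\nu_q(u_{-t}N^{-1}).$$
By (P1), the sets $u_{-t}N$ increase with $t$ and the sets $u_{-t}N^{-1}$ decrease. Hence $t\mapsto f_D(u_tq)$ is non-decreasing.

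We have $\pi(u_{-t}N^{-1})\subset-tE-C$. Since $C$ is acute, the sets $u_{-t}N^{-1}$ have empty intersection. The same holds for the sets $u_{-t}N$. Therefore
$$\lim_{t\to+\infty}f_D(u_tq)\geq\nu_q(N)>0,\qquad \lim_{t\to-\infty}f_D(u_tq)\leq-\nu_q(N^{-1})<0.$$

Consider the function $\varphi(q)=\frac{d}{dt}\big|_{t=0}f_D(u_tq)$. It is harmonic, because each $u_t$ is an isometry. We have just seen that it is non-negative and not identically zero. By the strong maximum principle, $\varphi>0$ everywhere. So $f_D$ has no critical points, and every orbit of the flow $u_t$ crosses $\WW(D)$ exactly once and transversally. The required diffeomorphism is $(t,q)\mapsto u_tq$.
\end{proof}

\subsection{Walls along a positive map}

Fix a positive map $\xi:\Lambda\to\FF$. We abbreviate $f_{D_I}$, $\WW(D_I)$ and $\HS(D_I)$ to $f_I$, $\WW_I$ and $\HS_I$. Thus $f_{I^c}=-f_I$.

\begin{lemma}
\label{lem:nesting}
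If $J\subsetneq I$, then $f_J<f_I$ everywhere. In particular, $\overline{\HS_J}\subset\HS_I$.
\end{lemma}

\begin{proof}
We have $D_J\subset D_I$ and $D_I^\vee\subset D_J^\vee$. Choose an arc $J'\subset I\cap J^c$. The non-empty open set $D_{J'}$ lies in $D_I\cap D_J^\vee$, and hence in $D_I\setminus D_J$. So $\nu_q(D_J)<\nu_q(D_I)$ for every $q$.
\end{proof}

The next lemma says that a nested sequence of half-spaces either converges to a half-space or has empty intersection. It takes the place of the distance estimates used in \cite{LL}.

\begin{lemma}
\label{lem:limit}
Suppose that $\Lambda$ is dense, and let $I_n=[x_n,y_n]$ be a decreasing sequence of arcs. Then $\xi(x_n)$ and $\xi(y_n)$ converge to flags $a$ and $b$.
\begin{enumerate}
\item If $a$ and $b$ are transverse, there is a diamond $D$ with extremities $a,b$ such that $f_{I_n}\to f_D$ pointwise.
\item Otherwise, for every $q\in\XX$ we have $f_{I_n}(q)<0$ for all large $n$.
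\end{enumerate}
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:chart} with $z\notin I_1$. The two sequences are monotone and lie in an order interval, so they converge by Lemma \ref{lem:order}.

(1) Since $G$ acts transitively on transverse pairs, there are $g_n\to1$ with $g_n(a,b)=(\xi(x_n),\xi(y_n))$. By (D1), $g_n^{-1}D_{I_n}$ equals a fixed diamond $D$ along a subsequence. Along it, $f_{I_n}=f_D\circ g_n^{-1}\to f_D$. The whole sequence converges because it is monotone.

(2) Every $u\in\bigcap_nD_{I_n}$ satisfies $a\leq u\leq b$. If $u$ were transverse to $a$, we would have $a<u\leq b$, so $a<b$, and $a,b$ would be transverse. Hence $\bigcap_nD_{I_n}$ lies in the proper subvariety of flags not transverse to $a$. It follows that $\nu_q(D_{I_n})\to0$. On the other hand, $\nu_q(D_{I_n}^\vee)\geq\nu_q(D_{I_1}^\vee)>0$.
\end{proof}

\begin{lemma}
\label{lem:continuity}
Suppose that $\Lambda=\partial\HH^2$ and that $\xi$ is continuous, and fix $q\in\XX$. Then $f_I(q)$ is a continuous function of $I$, and it is negative for all sufficiently short arcs.
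\end{lemma}

\begin{proof}
Let $I_n\to I$. As above, every subsequence has a further subsequence along which $D_{I_n}=g_nD$, with $g_n\to1$ and $D$ a diamond with extremities $\xi(\partial I)$. Take $w\in\operatorname{int}I$. For large $n$, the flag $g_n^{-1}\xi(w)$ belongs to both $D$ and $D_I$. So $D=D_I$, which proves continuity.

A flag is not transverse to itself. By Lemma \ref{lem:limit}(2), every point of the circle is therefore interior to an arc $J$ with $f_J(q)<0$. The second claim follows from compactness and Lemma \ref{lem:nesting}.
\end{proof}

\section{Ideal triangles}
\label{sec:triangles}

This section completes the proof of Theorem \ref{intro:triangle}.

\subsection{Definition of the triangles}

A positive triple $(F_1,F_2,F_3)$ is the image of three points of the circle under a positive map. These points cut the circle into three arcs $I_1,I_2,I_3$.

\begin{defi}
The \emph{ideal triangle} of the triple is
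$$\TT(F_1,F_2,F_3)=\{q\in\XX:f_{I_k}(q)<0\text{ for }k=1,2,3\}.$$
\end{defi}

\begin{prop}
\label{prop:triangle}
The three closed half-spaces $\overline{\HS_{I_k}}$ are pairwise disjoint. The ideal triangle is diffeomorphic to $\XX$, and its boundary is the union of the three walls $\WW_{I_k}$.
\end{prop}

\begin{proof}
For $j\neq k$ we have $I_j\subsetneq I_k^c$, so $f_{I_j}+f_{I_k}<0$ by Lemma \ref{lem:nesting}. This proves the first claim. By Proposition \ref{prop:wall}, the closure of the triangle is then a smooth manifold whose boundary consists of the three walls, and $\XX$ is obtained from it by attaching the collars $[0,\infty)\times\WW_{I_k}$. Attaching such collars to a manifold gives a manifold diffeomorphic to its interior.
\end{proof}

Let $\xi:\Lambda\to\FF$ be positive. A geodesic $\ell\subset\HH^2$ with endpoints in $\Lambda$ bounds two arcs, which have the same wall $\WW(\ell)$. An ideal triangle $\Delta\subset\HH^2$ with vertices in $\Lambda$ gives an ideal triangle $\TT(\Delta)\subset\XX$.

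\begin{lemma}
\label{lem:disjoint}
Let $\lambda$ be a family of pairwise disjoint geodesics with endpoints in $\Lambda$. The walls $\WW(\ell)$, for $\ell\in\lambda$, and the sets $\TT(\Delta)$, for $\Delta$ an ideal triangle with sides in $\lambda$, are pairwise disjoint.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:nesting} three times. Two distinct geodesics of $\lambda$ bound arcs $J\subsetneq I$, so their walls are disjoint.

Let $\Delta$ have arcs $I_1,I_2,I_3$. A geodesic of $\lambda$ bounds an arc contained in some $I_k$. Its wall then lies in $\overline{\HS_{I_k}}$, which misses $\TT(\Delta)$.

Finally, the vertices of another triangle $\Delta'$ lie in a single $I_k$. One of the three arcs of $\Delta'$ is then of the form $J^c$ with $J\subset I_k$, and $\TT(\Delta')\subset\HS_J\subset\HS_{I_k}$.
\end{proof}

\subsection{Comparison with parallel domains}

\begin{prop}
\label{prop:sl3}
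For $G=SL_3(\RR)$, our walls are the walls of \cite{LL}, and ideal triangles are parallel domains.
\end{prop}

\begin{proof}
Take $x_\infty=([e_1],\ker e_3^*)$ and $x_0=([e_3],\ker e_1^*)$. The diamond $D=Nx_0$ consists of the flags represented by a vector with signs $(+,+,+)$ and a covector with signs $(+,-,+)$. For $D^\vee$ the two sign patterns are exchanged. The points of all these flags lie in the component $c=\{e_1^*e_3^*>0\}$ of the complement of the two lines.

The wall that \cite[Section 2]{LL} attaches to $(x_\infty,x_0,c)$ is a closed hypersurface of $\XX$. It is the union over $s>0$ of the fixed sets of the involutions $\sigma_s\in SL_3(\RR)$ with eigenspaces $[se_1+e_3]$ and $\ker(e_1^*+se_3^*)$. Explicitly,
$$\sigma_se_1=s^{-1}e_3,\qquad \sigma_se_2=-e_2,\qquad \sigma_se_3=se_1.$$
Each $\sigma_s$ exchanges $D$ and $D^\vee$. By Remark \ref{rmk:fixed}, this hypersurface is contained in $\WW(D)$. It is open and closed in the connected manifold $\WW(D)$, so the two coincide.

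The side of a parallel domain joining two flags is defined by the component containing the point of the third flag. If the third flag lies in $D^\vee$, this component is $c$. So the parallel domain and the ideal triangle are bounded by the same three walls, and they agree.
\end{proof}

\section{Positive representations and fundamental domains}
\label{sec:reps}

We know that the walls and triangles of a lamination are disjoint. It remains to find out which points of $\XX$ they cover.

\subsection{Closed surfaces}

A geodesic lamination of $\HH^2$ is \emph{maximal} if its complementary regions are ideal triangles.

\begin{thm}
\label{thm:closed}
Let $\xi:\partial\HH^2\to\FF$ be continuous and positive, and let $\lambda$ be a maximal geodesic lamination of $\HH^2$. Then
$$\XX=\bigsqcup_\ell\WW(\ell)\ \sqcup\ \bigsqcup_\Delta\TT(\Delta),$$
where $\ell$ runs over the leaves of $\lambda$ and $\Delta$ over its complementary triangles.
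\end{thm}

\begin{proof}
Disjointness is Lemma \ref{lem:disjoint}. Let $q\in\XX$ lie on none of the walls $\WW(\ell)$. Then each leaf bounds exactly one arc $I$ with $f_I(q)>0$. By Lemma \ref{lem:continuity}, the lengths of these arcs are bounded away from zero. Since $\lambda$ is closed and $f_I(q)$ is continuous in $I$, one of them has minimal length. Call it $I$, and let $\ell$ be its leaf.

On the side facing $I$, the leaf $\ell$ is either a limit of other leaves or a side of a complementary triangle. In the first case, continuity gives a leaf bounding an arc $J\subsetneq I$ with $f_J(q)>0$. This contradicts minimality.

So there is a complementary triangle $\Delta$ with arcs $I^c,J,J'$, where $J\cup J'=I$. We have $f_{I^c}(q)<0$, and minimality gives $f_J(q)<0$ and $f_{J'}(q)<0$. Hence $q\in\TT(\Delta)$.
\end{proof}

A $\Theta$-positive representation $\rho$ of a closed surface group is discrete and faithful, and has a continuous equivariant positive boundary map \cite{GLW}. The decomposition above is then $\rho$-equivariant. The group acts freely on the complementary triangles, with $4g-4$ orbits. This proves Theorem \ref{intro:closed}.

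\subsection{Punctured surfaces}

Let $\Gamma<\operatorname{Isom}(\HH^2)$ be a non-uniform lattice, possibly with torsion, and let $\Lambda$ be its set of parabolic fixed points. Fix a $\Gamma$-invariant locally finite ideal triangulation of $\HH^2$ with vertex set $\Lambda$. It has finitely many orbits of triangles.

A \emph{positive framed representation} is a homomorphism $\rho:\Gamma\to\Gh$ together with an equivariant positive map $\xi:\Lambda\to\FF$. We do not assume that $\xi$ is continuous.

\begin{defi}
Let $z\in\Lambda$ be fixed by a parabolic element $\gamma\in\Gamma$. We say that $z$ is a \emph{funnel} if the eigenvalues of $\rho(\gamma)$ on $T_{\xi(z)}\FF$ all have modulus greater than $1$, or all have modulus less than $1$. This does not depend on the choice of $\gamma$.
\end{defi}

\begin{thm}
\label{thm:punctured}
Let $(\rho,\xi)$ be a positive framed representation. The sets $\overline{\TT(\Delta)}$ have disjoint interiors. Two of them meet only if the corresponding triangles share an edge, and then they meet along its wall. Their union $\Omega$ is open, and
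$$\XX\setminus\Omega=\bigsqcup_{z\text{ funnel}}\overline{\HS(D_z)},$$
where $D_z$ is a diamond having $\xi(z)$ as an extremity.
\end{thm}

\subsection{Proof of Theorem \ref{thm:punctured}}

By a \emph{ray} we mean a strictly decreasing sequence of arcs $(I_n)$ such that $I_n$ and $I_{n+1}$ are bounded by two sides of a triangle of the triangulation. Each step moves exactly one endpoint. We call the ray a \emph{fan at $z$} if $z$ is an endpoint of $I_n$ for all large $n$. We call it \emph{incomplete} if the limit flags given by Lemma \ref{lem:limit} are transverse.

The following two lemmas classify the incomplete rays.

\begin{lemma}
\label{lem:fan}
Every incomplete ray is a fan.
\end{lemma}

\begin{proof}
Suppose that an incomplete ray is not a fan. Both endpoints move infinitely often, so $I_{n+2}\subset\operatorname{int}I_n$ for infinitely many $n$. These pairs of arcs are bounded by sides of two adjacent triangles, so infinitely many of them lie in one $\Gamma$-orbit. The corresponding elements $g_n=\eps_{I_{n+2}}\eps_{I_n}$ are conjugate to each other.

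Both reflections converge to $\eps(a,b)$, where $a,b$ are the limit flags. Hence $g_n\to1$, and the common characteristic polynomial of the $g_n$ on $\lieg$ is that of the identity. This contradicts Lemma \ref{lem:notunipotent}.
\end{proof}

Up to initial terms there are two fans at $z$, one on each side. For each of them there are a parabolic $\gamma\in\Gamma$ fixing $z$ and an integer $p\geq1$ with $\gamma I_n=I_{n+p}$ for all large $n$. The other fan corresponds to $\gamma^{-1}$.

\begin{lemma}
\label{lem:funnel}
This fan is incomplete if and only if all eigenvalues of $g=\rho(\gamma)$ on $T_{\xi(z)}\FF$ have modulus greater than $1$.
\end{lemma}

\begin{proof}
Discard the initial terms. By Lemma \ref{lem:chart}, we may assume that $\xi(z)=x_\infty$ and $D_{I_n}=u_nN$, with $u_n<u_{n+1}$. The fan is incomplete exactly when $(u_n)$ converges in $U$. The Killing form identifies $T_{x_\infty}\FF$ with the dual of $\lieu$. The eigenvalue condition therefore says that the automorphism $\phi(u)=gug^{-1}$ has spectral radius less than $1$ on $\lieu$.

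Assume this condition, and write $gx_0=vx_0$ with $v\in U$. Then $g$ acts on $U\subset\FF$ by $u\mapsto\phi(u)v$, so
$$u_{n+kp}=\phi^k(u_n)\,\phi^{k-1}(v)\cdots\phi(v)\,v.$$
Both $\phi^k(u_n)$ and $\phi^k(v)$ tend to the identity exponentially fast. So this sequence is Cauchy for a right-invariant metric on $U$, and the fan is incomplete.

Conversely, assume that the fan is incomplete. Translating by an element of $U$, we may assume that $u_n\to1$. Then $g$ fixes $x_0$. It therefore preserves the grading and acts on $U\subset\FF$ by $\phi$. Since $\phi(u_n)=u_{n+p}$ and $\phi(u_nN)=u_{n+p}N$, it preserves $N$, and hence the cone $C\subset\lieg_1$.

We have $u_n<u_{n+1}\leq1$, so $w=\pi(u_n^{-1})$ lies in the interior of $C$. Moreover $g^kw=\pi(u_{n+kp}^{-1})\to0$. The set $C\cap(w-C)$ has non-empty interior, and $g^k$ maps it to $C\cap(g^kw-C)$. The latter shrinks to $\{0\}$ because $C$ is acute. Thus $g^k\to0$ on $\lieg_1$, and also on the Lie algebra $\lieu$ that it generates.
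\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:punctured}]
The claims about intersections follow from Proposition \ref{prop:triangle} and Lemma \ref{lem:disjoint}. If $\Delta$ and $\Delta'$ share an edge $\ell$, then $\TT(\Delta)\cup\WW(\ell)\cup\TT(\Delta')$ is the set where $f_I<0$ for the four outer arcs $I$ of their union. So $\Omega$ is open.

Let $q\notin\Omega$, and choose an arc $I_1$ bounded by an edge with $f_{I_1}(q)>0$. The triangle adjacent to this edge on the side of $I_1$ has arcs $I_1^c,J,J'$. Since $q\notin\Omega$, one of $f_J(q)$ and $f_{J'}(q)$ is positive. Repeating this step, we obtain a ray with $q\in\bigcap_n\HS_{I_n}$. It is incomplete by Lemma \ref{lem:limit}(2). By Lemmas \ref{lem:fan} and \ref{lem:funnel}, it is the unique incomplete fan at some funnel.

Now let $z$ be any funnel and let $(I_n)$ be its incomplete fan. By Lemmas \ref{lem:nesting} and \ref{lem:limit}(1), the functions $f_{I_n}$ decrease strictly to $f_{D_z}$, for a diamond $D_z$ with $\xi(z)$ as an extremity. Hence
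$$\bigcap_n\HS_{I_n}=\{f_{D_z}\geq0\}=\overline{\HS(D_z)}.$$
The arcs $I_n$ shrink to their endpoint $z$. They are eventually contained in one of the three arcs of any given triangle, so $\overline{\HS(D_z)}$ misses $\Omega$. Fans at distinct funnels eventually consist of disjoint arcs, so the corresponding half-spaces are disjoint by Lemma \ref{lem:nesting}.
\end{proof}

\subsection{Shear coordinates and reflection groups}

Let $G=PSL_n(\RR)$, and let $\Gamma$ be the fundamental group of an oriented punctured surface. The $\Gh$-orbit of a positive triple is determined by its $(n-1)(n-2)/2$ triple ratios, so these give the shape of an ideal triangle.

To glue two ideal triangles along a side, we use an element of $\Gh$ that matches the extremities and sends the diamond of one side to the opposite of the diamond of the other. Two such gluings differ by a positive diagonal matrix. This matrix preserves the wall and translates the flat of Remark \ref{rmk:fixed}, so it is a \emph{shear}. It is measured by the $n-1$ double ratios of the edge.

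By \cite{FG}, positive values of these ratios correspond bijectively to conjugacy classes of positive framed representations. By Theorem \ref{thm:punctured}, the manifold obtained from the corresponding gluing is $\rho(\Gamma)\backslash\Omega$.

\begin{coro}
Let $\lambda_1,\ldots,\lambda_n$ be the moduli of the eigenvalues of the holonomy around a puncture, on the successive quotients of the framing flag. The glued manifold is complete if and only if at no puncture this sequence is strictly increasing or strictly decreasing.
\end{coro}

\begin{proof}
The manifold is complete if and only if $\Omega=\XX$. The eigenvalues on the tangent space to $\FF$ at the framing flag have moduli $\lambda_j/\lambda_i$, for $i<j$.
\end{proof}

All orderings of the peripheral eigenvalues occur among positive framings \cite{FG}. So for $n\geq3$ there is a non-empty open set of complete gluings.

We finish with the group $W_3=\langle s_1,s_2,s_3\mid s_i^2\rangle$, generated by the reflections in the sides of an ideal triangle of $\HH^2$. Here $G$ is again arbitrary.

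\begin{coro}
\label{coro:W3}
Given a positive triple $(F_1,F_2,F_3)$, define $\rho:W_3\to\Gh$ by $\rho(s_i)=\eps(F_{i-1},F_{i+1})$. Then $\TT(F_1,F_2,F_3)$ is a fundamental domain for the action of $W_3$ on $\XX$.
\end{coro}

\begin{proof}
The stabilizer $\langle s_{i-1},s_{i+1}\rangle$ of the $i$-th vertex fixes $F_i$. So the triple extends to an equivariant map $\xi$ on the vertices of the tessellation of $\HH^2$.

We check positivity by adding one triangle at a time. Suppose that a positive polygon has been built, and normalize it as $u_1<\dots<u_k$, $x_\infty$, with the next triangle attached along the side $(u_k,x_\infty)$. The new vertex is the image under $\eps(u_k,x_\infty)$ of some $u_j\in u_kN^{-1}$. It lies in $u_kN$, so the enlarged polygon is positive.

The product of two reflections whose pairs contain $x_\infty$ has the form $(u\eps u^{-1})(v\eps v^{-1})$ with $u,v\in U$. It belongs to $U$, so there are no funnels.
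\end{proof}

\section{Critical exponents of the reflection group}
\label{sec:exponents}

In this section $G=SL_3(\RR)$, and $\rho_\tau$ is the representation of Corollary \ref{coro:W3} for a triple with triple ratio $\tau>0$. Let $\kappa$ be the Cartan projection, and put
$$\|(x,y,z)\|^2=\tfrac12(x^2+y^2+z^2),\qquad \alpha^H(x,y,z)=\tfrac12(x-z).$$
As in \cite{LL}, $h_\XX(\rho_\tau)$ and $h_H(\rho_\tau)$ are the exponential growth rates of the number of $\gamma\in W_3$ with $\|\kappa(\rho_\tau(\gamma))\|\leq T$ and with $\alpha^H(\kappa(\rho_\tau(\gamma)))\leq T$, respectively.

\subsection{Positivity of the matrix entries}

\begin{lemma}
\label{lem:nonincreasing}
The function $\tau\mapsto h_H(\rho_\tau)$ is non-increasing on $[1,\infty)$.
\end{lemma}

\begin{proof}
Write $\tau=s^3$, and let
$$\sigma=\begin{pmatrix}-1&0&0\\0&1&0\\0&0&-1\end{pmatrix},\qquad
S=\frac1s\begin{pmatrix}0&0&1\\0&-1&-1\\ \tau&1+\tau&1\end{pmatrix}.$$
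The matrix $S$ has order three. It cyclically permutes $x_\infty$, $x_0$ and the flag with vector $(1,-1,1)$ and covector $(\tau,1+\tau,1)$. This triple has triple ratio $\tau$, and its three reflections are the conjugates of $\sigma$ by powers of $S$. Moreover,
$$-\sigma S=\frac1s\begin{pmatrix}0&0&1\\0&1&1\\ \tau&1+\tau&1\end{pmatrix},\qquad
-\sigma S^{-1}=\frac1{s^2}\begin{pmatrix}\tau&1+\tau&1\\ \tau&\tau&0\\ \tau&0&0\end{pmatrix}.$$

For $\gamma\in W_3$ we can write $\rho_\tau(\gamma)=\pm S^iM_\gamma S^j$, where $M_\gamma$ is a product of these two matrices, given by a word independent of $\tau$. The sum of the entries of $M_\gamma$ is a Laurent polynomial $P_\gamma(s)=\sum_kc_ks^k$ with $c_k\geq0$. Up to factors bounded in terms of $s$ alone, $\|\rho_\tau(\gamma)\|$ equals $P_\gamma(s)$.

Duality inverts the triple ratio, so the contragredient of $\rho_\tau$ is conjugate to $\rho_{1/\tau}$. Hence $\|\rho_\tau(\gamma)^{-1}\|$ is comparable to $P_\gamma(1/s)$, and $\exp(2\alpha^H(\kappa(\rho_\tau(\gamma))))$ is comparable to
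$$P_\gamma(s)P_\gamma(1/s)=\sum_{k,l}c_kc_l\cosh\big((k-l)\log s\big).$$
This is non-decreasing for $s\geq1$, and bounded factors do not affect the growth rate.
\end{proof}

\subsection{Strict monotonicity}

\begin{thm}
\label{thm:monotone}
For every $\tau>0$ we have $h_\XX(\rho_\tau)=h_H(\rho_\tau)$. This function is strictly decreasing on $[1,\infty)$.
\end{thm}

\begin{proof}
For $\tau=1$ the representation is Fuchsian and both exponents equal $1$. For $\tau\neq1$ the image is Zariski dense, since it is irreducible, contains regular unipotents and preserves no conic.

In that case Quint \cite{Q} shows that the growth indicator $\psi$ is concave, and that the two exponents are the maxima of $\psi(v)/\|v\|$ and of $\psi(v)/\alpha^H(v)$ on the Weyl chamber. The function $\psi$ is homogeneous and invariant under the opposition involution $\iota$. Since $\frac12(v+\iota v)=\alpha^H(v)v_0$ with $v_0=(1,0,-1)$, we get
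$$\psi(v)\leq\alpha^H(v)\,\psi(v_0)\leq\|v\|\,\psi(v_0),$$
with equality at $v_0$. So both exponents equal $\psi(v_0)$.

On the orientation-preserving subgroup of $W_3$, the $\rho_\tau$ are holonomies of finite area convex projective structures \cite{Ma}. They form an analytic path of cusped Hitchin representations. For such representations, $h_H$ equals the growth rate of hyperbolic conjugacy classes ordered by Hilbert length \cite{BCZZ}. This growth rate is real analytic in the representation \cite[Theorem 1.2]{BCKM}.

The function $h_H(\rho_\tau)$ is not constant, since it tends to $1/2$ as $\tau\to\infty$ by \cite{LL}. It is therefore constant on no interval, and Lemma \ref{lem:nonincreasing} finishes the proof.
\end{proof}

\appendix

\section{A thin group that is not relatively Anosov}
\label{sec:thin}

Write $\sigma_1\geq\sigma_2\geq\sigma_3$ for the singular values. A subgroup of $SL_3(\RR)$ is \emph{divergent} if $\sigma_1/\sigma_2\to\infty$ along every sequence of distinct elements. By passing to inverses, this is equivalent to the same condition on $\sigma_2/\sigma_3$. Relatively Anosov subgroups are divergent, whatever their peripheral structure \cite{KL,ZZ}.

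We take two loxodromic elements such that the attracting point of one lies on the repelling line of the other. This prevents divergence. It also makes the usual leading term of their products vanish, leaving two competing terms. We choose the matrices so that these two terms have the same sign and cannot cancel.

\subsection{The construction}

Let $\omega=(1+\sqrt5)/2$ and $\lambda=\omega^2$. Write $z\mapsto\bar z$ for Galois conjugation, so that $\bar\lambda=\lambda^{-1}$. The lattice
$$\{(z,n,\bar z):z\in\ZZ[\omega],\ n\in\ZZ\}\subset\RR^3$$
is preserved by $a=\operatorname{diag}(\lambda,1,\lambda^{-1})$ and by
$$d=\begin{pmatrix}1&1&2\\1&1&1\\2&1&1\end{pmatrix},\qquad
d^{-1}=\begin{pmatrix}0&-1&1\\-1&3&-1\\1&-1&0\end{pmatrix}.$$
Put $b=d^{-1}ad$. In the basis $(1,0,1)$, $(\omega,0,\bar\omega)$, $(0,1,0)$ of the lattice, $a$ and $b$ are the integer matrices of Theorem \ref{intro:thin}. We keep working in the standard basis. For $x=\lambda^m$ and $y=\lambda^n$,
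\begin{equation}
\label{eq:block}
d\,(a^mb^n)\,d^{-1}=-dM,\qquad\text{where}\quad
M=\begin{pmatrix}0&x&-x/y\\ y&-3&1/y\\ -y/x&1/x&0\end{pmatrix}.
\end{equation}
Consider the closed acute convex cone
$$K=\{v\in\RR^3:0\leq v_i\leq3v_j\text{ for all }i,j\}.$$

\begin{lemma}
\label{lem:cone}
If $|m|,|n|\geq5$, then one of the matrices $\pm dM$ sends $K\setminus\{0\}$ into the interior of $K$, and multiplies the smallest coordinate by at least $\lambda^{(|m|+|n|)/4}$.
\end{lemma}

\begin{proof}
Put $\mu=\lambda^5>120$.

Suppose first that $m$ and $n$ have the same sign, and let $R=\max(\lambda^{|m|},\lambda^{|n|})$. Then $R$ is an entry of $M$. The negative entries of $M$ are $-x/y$, $-y/x$ and $-3$, and their absolute values add up to at most $5R/\mu$.

Suppose now that the signs are opposite, and let $R=\lambda^{|m|+|n|}$. Then $R$ is an entry of $-M$. The negative entries of $-M$ are $-x^{\pm1}$ and $-y^{\pm1}$, and their absolute values add up to at most $4R/\mu$.

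In both cases $R\geq\lambda^{(|m|+|n|)/2}$, and one of $\pm M$ equals $M^+-M^-$, where $M^+$ and $M^-$ are non-negative, $M^+$ has an entry equal to $R$, and the entries of $M^-$ add up to less than $R/24$.

Let $v\in K$ have smallest coordinate $1$. The coordinates of $M^+v$ add up to a number $Q\geq R$, and those of $M^-v$ add up to at most $R/8\leq Q/8$. All entries of $d$ are $1$ or $2$. So every coordinate of $d(M^+-M^-)v$ lies in $[3Q/4,\,2Q]$. The lemma follows, since $8/3<3$ and $3R/4\geq R^{1/2}$.
\end{proof}

\subsection{Properties of the group}

\begin{thm}
\label{thm:thin}
For $k\geq5$, the group $\Gamma=\langle a^k,b^k\rangle$ is free of rank two, quasi-isometrically embedded and thin. Its non-trivial elements have three eigenvalues of distinct moduli. It is not divergent, and hence not relatively Anosov.
\end{thm}

\begin{proof}
Consider a word
$$w=a^{m_1}b^{n_1}\cdots a^{m_r}b^{n_r},\qquad r\geq1,\quad m_i,n_i\in k\ZZ\setminus\{0\}.$$
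By \eqref{eq:block} and Lemma \ref{lem:cone}, one of $\pm dwd^{-1}$ sends $K\setminus\{0\}$ into the interior of $K$, and
$$\|dwd^{-1}\|\geq\lambda^{\sum_i(|m_i|+|n_i|)/4}.$$
Every non-trivial reduced word in $a^k,b^k$ is conjugate to such a word or to a non-trivial power of a generator. So $\Gamma$ is free. Every reduced word takes the above form after multiplying, if necessary, by $a^k$ on the left and by $b^k$ on the right. Hence $\log\|\gamma\|$ grows linearly in the word length of $\gamma$, and $\Gamma$ is quasi-isometrically embedded.

By the Perron--Frobenius theorem for cones, $w$ has a simple eigenvalue whose modulus is strictly larger than that of the others. The same holds for non-trivial powers of $a$ and $b$, and so for every non-trivial $\gamma\in\Gamma$. Applying this to $\gamma$ and to $\gamma^{-1}$, we see that the three moduli are distinct.

Now let $\gamma_n=a^nb^n$, where $n\to+\infty$ in $k\ZZ$. Taking $x=y=\lambda^n$ in \eqref{eq:block} gives $\|\gamma_n\|\asymp\lambda^n$. On the other hand, $\gamma_n^{-1}=d^{-1}(a^{-n}da^{-n})$, and the last diagonal entry of $d$ is non-zero. So $\|\gamma_n^{-1}\|\asymp\lambda^{2n}$. Since $\sigma_1\sigma_2\sigma_3=1$,
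$$\frac{\sigma_1(\gamma_n)}{\sigma_2(\gamma_n)}=\frac{\|\gamma_n\|^2}{\|\gamma_n^{-1}\|}\asymp1.$$
Thus $\Gamma$ is not divergent.

It remains to prove that $\Gamma$ is thin. The eigenvectors of $b$ are the columns of $d^{-1}$, and its eigencovectors are the rows of $d$. None of them lies on a coordinate axis. So non-trivial powers of $a$ and $b$ have no common invariant line or plane, and the identity component of the Zariski closure of $\Gamma$ is irreducible. This component is therefore $SL_3$ or the special orthogonal group of a non-degenerate quadratic form. In the second case we would have $\|\gamma\|\asymp\|\gamma^{-1}\|$ on $\Gamma$, which fails for $\gamma_n$. So $\Gamma$ is Zariski dense. Finally, $\Gamma$ has infinite index, because it is free and every finite index subgroup of $SL_3(\ZZ)$ contains $\ZZ^2$.
\end{proof}

Since $k$ is arbitrary, every finite index subgroup of $SL_3(\ZZ)$ contains such a group.

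\end{document}
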